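# Irredundant covers of groups and a conjecture of Pyber

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a_1H_1,\dots,a_kH_k$ be cosets that cover a group $G$, none of them superfluous, and let $D=H_1\cap\cdots\cap H_k$. We prove that $[G:D]\le k^k/k!$ if $G$ is abelian, which confirms conjectures of Pyber and Szegedy. We also prove that $[G:D]\le e^{10(k-1)}$ for an arbitrary group $G$ if the cosets are subgroups. Thus the largest possible index for an irredundant cover by $k$ subgroups is exponential in $k$.

## 1. Introduction

Let $G$ be a group. A system
$$\{a_iH_i\}_{i=1}^k\tag{1.1}$$
of left cosets is a *cover* of $G$ if its union is $G$. It is *irredundant* if each coset contains a *private* element, that is, one lying in no other coset of the system. In 1954 Neumann [N] proved that the index of $H_1\cap\cdots\cap H_k$ is then finite and bounded in terms of $k$. Tomkinson [T] obtained the bound
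$$\Big[G:\bigcap_{i=1}^kH_i\Big]\le k!,\tag{1.2}$$
which is attained by the cosets $\{g:g(i)=1\}$ in the symmetric group $S_k$. For covers by subgroups he improved (1.2) by a polynomial factor.

The known examples for abelian groups, and for covers by subgroups, are only exponential. For instance, let $\ell_0,\dots,\ell_3$ be the lines through the origin of $\mathbb F_3^2$. The group $(\mathbb F_3^2)^m$ is irredundantly covered by $\ell_0^m$ and the $3m$ subgroups
$$\{x:\ x_1,\dots,x_{j-1}\in\ell_0,\ x_j\in\ell_s\}\qquad(1\le j\le m,\ 1\le s\le3).$$
Here the index is $9^{(k-1)/3}$. The following conjecture is due to Pyber for subgroups and to Szegedy for cosets (cf. [Py], [Sz] and [NPT]).

**Conjecture 1.1** (Pyber, Szegedy). *There is a constant $C$ such that $[G:\bigcap_iH_i]\le C^k$ for every irredundant cover (1.1) of an abelian group.*

Nagy, Pach and Tomon [NPT] proved the bound $e^{O(k\log\log k)}$, which is the best previous result known to us. For arbitrary groups, it has been an open problem since [T] whether an exponential bound holds for covers by subgroups (cf. [Sz] and [NPT]).

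We settle both questions.

**Theorem 1.1.** *If (1.1) is an irredundant cover of an abelian group $G$, then*
$$\Big[G:\bigcap_{i=1}^kH_i\Big]\le\frac{k^k}{k!}\le e^{k-1}.\tag{1.3}$$

*Remark* 1.1. By the example above, the optimal base of the exponential lies between $9^{1/3}=2.08\ldots$ and $e$. We do not determine it.

**Theorem 1.2.** *Let (1.1) be an irredundant cover of a group $G$. Suppose that either*

(i) *all the cosets $a_iH_i$ are subgroups, or*

(ii) *no finite quotient of $G$ has a composition factor $A_m$ with $m\ge9$ (for example, $G$ is solvable).*

*Then*
$$\Big[G:\bigcap_{i=1}^kH_i\Big]\le e^{10(k-1)}.\tag{1.4}$$

*Remark* 1.2. The example in $S_k$ shows that some hypothesis is needed. We have not optimized the constant $10$. The proof of Theorem 1.2 uses one consequence of the classification of finite simple groups, namely (F4) below.

Theorem 1.1 has the following consequence in linear algebra. Logarithms are natural throughout.

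**Theorem 1.3.** *Let $q$ be a prime power.*

(i) *If $k$ affine hyperplanes form an irredundant cover of $\mathbb F_q^n$ and their normals have rank $r$, then $k\ge1+r\log q$.*

(ii) *If $M_1,\dots,M_t\in GL_n(\mathbb F_q)$ and $1\le t\le\log q$, then there is an $x\in\mathbb F_q^n$ such that none of $M_1x,\dots,M_tx$ has a zero entry.*

*Proof.* The index in (1.3) equals $q^r$, which gives (i). If (ii) fails, then the hyperplanes $(M_sx)_j=0$ contain an irredundant cover, with $k$ members say. Their normals have rank at least $k/t$, so (i) gives $k\ge1+k$, a contradiction. ∎

One step of our proof parallels an argument of Pan and Sun [PS, Lemma 2.1]. They considered lines covering a planar grid, each with a private point. They bounded the number of lines by multiplying their equations and applying the Combinatorial Nullstellensatz [A] to the product.

We lift a cover of an abelian group to a cover of the lattice points in a box by hyperplanes, and we form the same product. These points need not form a Cartesian product, so we replace the Nullstellensatz by a count of leading exponents, in the spirit of its coefficient formula (cf. [KP]). Treating such exponents as a semigroup is an idea of Okounkov [O]. The descent through private elements in Lemma 2.3 is adapted from [Sz] and [NPT]. The ordering of chief factors in Section 3 is modelled on the crowns of Gaschütz [G].

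Section 2 contains the key lemma and three lemmas on finite groups. Theorems 1.1 and 1.2 are proved in Section 3.

## 2. Some lemmas

We write $[k]=\{1,\dots,k\}$.

**Lemma 2.1.** *Let a finite abelian group $K$ be covered by cosets $a_i+L_i$ $(i\in[k])$, where every $K/L_i$ is cyclic. Then there is a nonempty $J\subseteq[k]$ with*
$$\Big[K:\bigcap_{j\in J}L_j\Big]\le\frac{|J|^{|J|}}{|J|!}.\tag{2.1}$$

*Proof.* Choose an epimorphism $\chi_i:K\to\mathbb Z/m_i\mathbb Z$ with kernel $L_i$, and let $b_i\in[0,m_i)$ represent $\chi_i(a_i)$. For nonempty $J\subseteq[k]$ and $\tau\in\mathbb Z_{>0}^J$, let $X_J(\tau)$ be the set of $y\in\mathbb Z^J$ such that

- $0\le y_j<m_j\tau_j$ for all $j\in J$, and
- some $g\in K$ satisfies $y_j\equiv\chi_j(g)\pmod{m_j}$ for all $j\in J$.

Order exponent vectors by total degree and then lexicographically. For a nonzero function $\mu:X_J(\tau)\to\mathbb R$, put
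$$\hat\mu(z)=\sum_y\mu(y)e^{y\cdot z}=\sum_\alpha M_\alpha(\mu)\frac{z^\alpha}{\alpha!},\qquad M_\alpha(\mu)=\sum_y\mu(y)y^\alpha.$$
The *leading exponent* of $\mu$ is the first $\alpha$ with $M_\alpha(\mu)\ne0$. Let $E_J(\tau)$ be the set of all leading exponents. Distinct exponentials are linearly independent, so Gaussian elimination gives
$$|E_J(\tau)|=|X_J(\tau)|=\Big[K:\bigcap_{j\in J}L_j\Big]\prod_{j\in J}\tau_j.\tag{2.2}$$
We have $X_J(\tau)+X_J(\tau')\subseteq X_J(\tau+\tau')$. Multiplying power series therefore gives
$$E_J(\tau)+E_J(\tau')\subseteq E_J(\tau+\tau').\tag{2.3}$$

We claim that no $\alpha\in E_{[k]}(\tau)$ satisfies $\alpha_i\ge\tau_i$ for all $i$. Suppose that the leading exponent $\alpha$ of some $\mu$ does. Since the cosets cover $K$, the polynomial
$$P(y)=\prod_{i=1}^k\bigg(y_i^{\alpha_i-\tau_i}\prod_{t=0}^{\tau_i-1}(y_i-b_i-tm_i)\bigg)$$
vanishes on $X_{[k]}(\tau)$. It equals $y^\alpha$ plus terms of smaller degree. Hence $0=\sum_y\mu(y)P(y)=M_\alpha(\mu)$, which is absurd.

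By (2.3), the set
$$\Sigma=\{\alpha-\tau:\ \tau\in\mathbb Z_{>0}^k,\ \alpha\in E_{[k]}(\tau)\}$$
is closed under addition. Its convex hull misses the open positive orthant. Otherwise a rational convex combination of its elements would be positive, and clearing denominators would contradict the claim. By separation there is a nonzero $\lambda\in\mathbb R_{\ge0}^k$ with $\lambda\cdot v\le0$ for all $v\in\Sigma$.

Let $J$ be the support of $\lambda$. We show that
$$\sum_{j\in J}\lambda_j\alpha_j\le\sum_{j\in J}\lambda_j\tau_j\qquad\text{for all }\tau\in\mathbb Z_{>0}^J,\ \alpha\in E_J(\tau).\tag{2.4}$$
Let $\mu$ have leading exponent $\alpha$, and let $d$ be the total degree of $\alpha$. Extend $\tau$ to $\tau'\in\mathbb Z_{>0}^k$ by setting $\tau_i'=d+1$ for $i\notin J$.

The fibre of $X_{[k]}(\tau')$ over any $y\in X_J(\tau)$ contains a Cartesian product with $d+1$ values in each coordinate outside $J$. By Lagrange interpolation, we can give its points weights such that the weighted sum of any polynomial of degree at most $d$ is its value at $(y,0)$. Distribute $\mu(y)$ according to these weights, for every $y$. The resulting function has leading exponent $(\alpha,0)$. Thus $(\alpha,0)-\tau'\in\Sigma$, and (2.4) follows.

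Finally, put $s=|J|$ and $\tau_j=\lceil N/\lambda_j\rceil$. By (2.4), the set $E_J(\tau)$ lies in the simplex given by $\alpha\ge0$ and $\sum_j\lambda_j\alpha_j\le sN+O(1)$. Comparing its number of lattice points with (2.2), we get
$$\Big[K:\bigcap_{j\in J}L_j\Big]\frac{N^s}{\prod_{j\in J}\lambda_j}\le\frac{(sN+O(1))^s}{s!\prod_{j\in J}\lambda_j}.$$
Letting $N\to\infty$ gives (2.1). ∎

For nonabelian groups we need the following known facts.

**(F1)** If $T$ and $K$ are subnormal subgroups of a finite group and $T$ is nonabelian simple, then $T\le K$ or $[T,K]=1$ ([KS, 6.5.2]).

**(F2)** For $m\ge9$, every proper subgroup of $A_m$ of index less than $\binom m2$ is a point stabilizer ([DM, Theorem 5.2A]).

**(F3)** A primitive permutation group of degree $n$ that does not contain $A_n$ has order less than $4^n$ ([PrS]).

**(F4)** Every finite simple group $T$ is generated by two elements ([AG]). Hence $|\mathrm{Aut}\,T|\le|T|^2$.

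**(F5)** If a subgroup of a direct product of finite nonabelian simple groups projects onto every factor, then it is a direct product of full diagonal subgroups, taken over the blocks of a partition of the factors ([Sc]).

For the rest of this section, fix a finite group $G$ and a chief series $1=N_0<\cdots<N_r=G$. By a *component* we mean a simple direct factor of a nonabelian $N_j/N_{j-1}$. The group $G$ permutes the components by conjugation, acting on the right. For $L\le G$, let $L_T$ be the stabilizer in $L$ of the component $T$.

A component $T\le N_j/N_{j-1}$ *belongs to* a subnormal subgroup $K$ if $T\le KN_{j-1}/N_{j-1}$. If it does not, then $K$ centralizes $T$ by (F1).

Call $T$ *large* if $T\cong A_m$ with $m\ge9$. In that case let $\Omega_T$ be the set of its $m$ subgroups of index $m$, on which $T$ acts as the alternating group. Call $L\le G$ *tame* if there is no large $T$ such that $L_T$ has exactly one fixed point in $\Omega_T$.

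**Lemma 2.2.** (i) *If $L'$ is subnormal in $L$ and $L'_T$ has exactly one fixed point in $\Omega_T$, then so does $L_T$. In particular, subnormal subgroups of tame subgroups are tame.*

(ii) *If $K$ is subnormal in $G$, $L\le K$ is tame and $D\trianglelefteq K$, then $LD$ is tame.*

*Proof.* If a normal subgroup of a permutation group has a unique fixed point, then that point is also the unique fixed point of the whole group. Applying this along a subnormal chain gives (i).

For (ii), let $T$ be large. If $T$ belongs to $D$, then $(LD)_T$ is transitive on $\Omega_T$. Otherwise $D$ centralizes $T$, so $(LD)_T=L_TD$ has the same fixed points as $L_T$. ∎

Let $K$ be subnormal in $G$ and let $x\in G$. We use three more terms.

- A coset $aL\subseteq xK$ is *admissible* if $L$ is tame, or if $aL=H\cap xK$ for some subgroup $H\le G$.
- A subgroup $L<K$ is *quasiprimitive* in $K$ if $LD=K$ for every $D\trianglelefteq K$ with $D\not\le L$.
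- A cover of $xK$ by admissible cosets $a_iL_i$ is *reduced* if every $L_i$ is proper in $K$ and every tame $L_i$ is quasiprimitive in $K$.

We write $R_i$ for the largest normal subgroup of $K$ contained in $L_i$.

**Lemma 2.3.** *Let $\phi$ be a nondecreasing function with $\phi(1)=1$ and $\phi(a)\phi(b)\le\phi(a+b-1)$. Suppose that for every subnormal $K$ and every reduced cover of a coset $xK$, there is a nonempty set $J$ of indices with*
$$\Big[K:\bigcap_{j\in J}R_j\Big]\le\phi(|J|).\tag{2.5}$$
*Then, for every subnormal $K$ and every irredundant cover of $xK$ by admissible cosets $a_1L_1,\dots,a_kL_k$, the group $\bigcap_iL_i$ contains a subnormal subgroup of $G$ whose index in $K$ is at most $\phi(k)$.*

*Proof.* We use induction first on $|K|$, then on $k$, and then on $\sum_i[K:L_i]$. The case $k=1$ is trivial. Let $k\ge2$, so that every $L_i$ is proper.

Call a nonempty set $J\subsetneq[k]$ *good* if $\bigcap_{j\in J}L_j$ contains a subnormal subgroup $K'$ with $[K:K']\le\phi(|J|+1)$. We first show that it suffices to find a good set.

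Take a maximal good $J$, with its subgroup $K'$, and a private element $y$ of a coset indexed outside $J$. The cosets indexed by $J$ are unions of left cosets of $K'$, so they miss $yK'$. Choose a minimal set $I$, disjoint from $J$, whose cosets cover $yK'$. Their intersections with $yK'$ are admissible by Lemma 2.2(i). Since $K'<K$, induction gives a subnormal $K''\le K'\cap\bigcap_{i\in I}L_i$ with
$$[K:K'']\le\phi(|J|+1)\phi(|I|)\le\phi(|J\cup I|).$$
By maximality $J\cup I=[k]$, so $K''$ is the required subgroup.

Suppose next that some tame subgroup, say $L_k$, is not quasiprimitive. Then $L_k<L_kD<K$ for some $D\trianglelefteq K$. Replace $a_kL_k$ by $a_kL_kD$, which is admissible by Lemma 2.2(ii), and pass to an irredundant subcover. This subcover consists of the new coset and the cosets indexed by a nonempty set $J\subseteq[k-1]$. By induction, $J$ is good.

In the remaining case the cover is reduced, and we take $J$ as in (2.5). If $J=[k]$ we are done, and otherwise $J$ is good. ∎

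From now on, an *orbit* means an orbit of $K$ on the components that belong to $K$. For an orbit $O$, put $N_O=\prod_{T\in O}T$. Refining the series $(K\cap N_j)_j$ gives a chief series of $K$ whose nonabelian factors are, up to $K$-isomorphism, the groups $N_O$. Let $R_O=C_K(N_O)$, and let $S_O$ consist of the elements of $K$ that induce inner automorphisms of $N_O$. Then $S_O/R_O\cong N_O$.

Let $n=|O|$ and $T\in O$.

- If $T\cong A_m$ is large, put $q=\frac13\binom m2$ and $\delta_O=3^{-n}$.
- Otherwise put $q=\min\{\nu,\sqrt{|T|}\}$ and $\delta_O=1$, where $\nu$ is the least index of a proper subgroup of $T$.

In both cases put $\theta_O=q^n$. Note that $q\ge5$.

**Lemma 2.4.** *Let $K$ be subnormal in $G$. Every orbit $O$ satisfies*
$$\log[K:R_O]\le3\theta_O.\tag{2.6}$$
*Moreover, let $L$ be tame and quasiprimitive in $K$, and let $R$ be the largest normal subgroup of $K$ in $L$. Then one of the following holds.*

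(A) *The group $K/R$ has an abelian minimal normal subgroup $S/R$, with $C_K(S/R)=S$ and $L\cap S=R$.*

(B) *There are one or two orbits $O$, called the orbits of $L$, such that $R$ is the intersection of the groups $R_O$. These orbits have the same $S_O$, and each satisfies $[K:L]\ge\theta_O/\delta_O$.*

*Proof.* If $T$ is large, then $\log|\mathrm{Aut}\,T|=\log m!\le\binom m2=3q$. Otherwise $|T|<4^\nu$. This follows from (F3), or by inspection when $T\cong A_\nu$ with $\nu\le8$. Also $\log|T|\le\sqrt{|T|}$, so (F4) gives $\log|\mathrm{Aut}\,T|\le2q\log4<3q$. In both cases
$$\log[K:R_O]\le n\log|\mathrm{Aut}\,T|+\log n!\le3nq+\binom n2\le3q^n.$$

Every nontrivial normal subgroup of $K/R$ is transitive on the cosets of $L$, so its centralizer is semiregular. Let $M/R$ be a minimal normal subgroup. If it is abelian, then it is regular and self-centralizing, and (A) holds with $S=M$.

Otherwise $M/R$ is $K$-isomorphic to some $N_O$. If its centralizer in $K/R$ is trivial, then $R=R_O$. If not, its centralizer $M'/R$ is regular. It is then a second nonabelian minimal normal subgroup, $K$-isomorphic to some $N_{O'}$, and its own centralizer is $M/R$. In this case $R_O=M'$, $R_{O'}=M$, $R=R_O\cap R_{O'}$ and $S_O=MM'=S_{O'}$.

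It remains to bound the index. Let $Y$ be the image of $L\cap M$ in $N_O$. Since $K=LM$, we have $[K:L]=[N_O:Y]>1$, and $L$ is transitive on $O$. As $L$ normalizes $Y$, the projections of $Y$ to the members of $O$ all have the same index $u$.

If $u=1$, then the blocks in (F5) have a common size at least $2$, so $[K:L]\ge|T|^{n/2}\ge\theta_O/\delta_O$. If $u>1$, then $[K:L]\ge u^n$, which suffices when $T$ is not large. When $T$ is large, $L\cap M$ is tame by Lemma 2.2(i). Its projection is therefore not a point stabilizer, and (F2) gives $u\ge\binom m2=3q$. ∎

## 3. Proofs of Theorems 1.1–1.2

By Neumann's theorem, $\bigcap_iH_i$ contains a normal subgroup of finite index. Factoring it out, we assume in both proofs that $G$ is finite.

*Proof of Theorem 1.1.* Put
$$\phi(k)=\frac{k^k}{k!}=\prod_{j=1}^{k-1}\Big(1+\frac1j\Big)^j.$$
The factors increase with $j$ and lie between $2$ and $e$. Hence $\phi(k)\le e^{k-1}$ and $\phi(a)\phi(b)\le\phi(a+b-1)$.

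In an abelian group every subgroup is tame, and a quasiprimitive subgroup has prime index. So Lemma 2.1 gives (2.5) for every reduced cover. Lemma 2.3 with $K=G$ now gives (1.3). ∎

*Proof of Theorem 1.2.* The cosets (1.1) are admissible for $K=G$. This is clear in case (i), and in case (ii) there are no large components. By Lemma 2.3, it suffices to verify (2.5) for $\phi(k)=e^{10(k-1)}$.

Consider a reduced cover $\{a_iL_i\}$ of $xK$, and let $I$ be the set of indices $i$ for which $L_i$ is tame. Suppose, for a contradiction, that
$$\log\Big[K:\bigcap_{j\in J}R_j\Big]>10(|J|-1)\qquad\text{for all nonempty }J\subseteq I.\tag{3.1}$$

For $h\in G$ and a large component $T$, let $\ell$ be the length of the cycle of $h$ through $T$. Let $\rho_T(h)$ be the permutation of $\Omega_T$ induced by $h^\ell$. Whether $\rho_T(h)$ has a fixed point depends only on $h$ and the cycle. We shall construct $h\in xK$ with two properties:

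(a) $h\notin a_iL_i$ for all $i\in I$;

(b) $\rho_T(h)$ is a derangement for every large $T$ belonging to $K$.

Such an $h$ is not covered. Indeed, if $i\notin I$, then $a_iL_i=H\cap xK$ for some $H\le G$, and $L_i=H\cap K$ is subnormal in $H$. For some large $T$, the group $(L_i)_T$ has exactly one fixed point in $\Omega_T$, and this $T$ must belong to $K$. By Lemma 2.2(i), $H_T$ fixes a point of $\Omega_T$. Hence no element of $H$ satisfies (b).

*Step 1. Ordering the stages.* Each $i\in I$ has type (A) or (B) as in Lemma 2.4. For type (A), write $S_i$ for the subgroup $S$ given there. We construct $h$ in stages, and each stage has a pair $(R,S)$ of normal subgroups of $K$.

- Each orbit $O$ gives a stage, with pair $(R_O,S_O)$.
- Each subgroup $S$ that occurs among the $S_i$ gives an *abelian* stage, with $R=\bigcap_{S_i=S}R_i$.

Let $\mathcal O$ be a nonempty set of orbits. Let $J$ be the set of indices of type (B) all of whose orbits lie in $\mathcal O$. If $J\ne\emptyset$, then (2.6) and (3.1) give $10(|J|-1)<3\sum_{O\in\mathcal O}\theta_O$. Since $\theta_O\ge5$, we have in every case
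$$2|J|<\sum_{O\in\mathcal O}\theta_O.$$
Hence some $O\in\mathcal O$ is an orbit of fewer than $\theta_O$ members of $J$. Place this orbit last and repeat with the others.

In this way we order the orbits with any given value of $S_O$, so that each $O$ is the last orbit of fewer than $\theta_O$ indices. Now arrange all the stages so that $|S|$ is nonincreasing and these orders are respected.

*Step 2. Independence of the stages.* For a stage $(R,S)$, let $U$ be the intersection of $S$ with the groups $R'$ of all earlier stages $(R',S')$. We claim that
$$UR=S.\tag{3.2}$$

For a chief factor $F=X/Y$ of $K$, let $\iota(F)$ consist of the elements of $K$ that induce inner automorphisms of $F$. This group contains $X$ and depends only on the $K$-isomorphism class of $F$. Every chief factor between the two members of the pair $(R,S)$ of a stage has $\iota(F)=S$.

Suppose that (3.2) fails, and take a chief factor $F$ between $UR$ and $S$. Then $\iota(F)=S$. Since $F$ also lies between $U$ and $S$, the Jordan–Hölder theorem shows that it is $K$-isomorphic to a chief factor $X/Y$ above $R'$, for some earlier stage $(R',S')$. We may assume that $S'\le Y$ or $X\le S'$.

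If $S'\le Y$, then $S'<X\le S$, contrary to the ordering. If $X\le S'$, then $S'=S$, and either both stages are abelian or both come from orbits. Two distinct abelian stages have different groups $S$. Two distinct orbits give distinct nonabelian factors of one chief series, and these have different centralizers. Both alternatives are therefore impossible, which proves (3.2).

*Step 3. Choosing $h$.* Start with $h=x$. At each stage we replace $h$ by $hu$ for a suitable $u\in U$. All later multipliers lie in the group $R$ of the present stage. So an index of type (A) that is avoided at its abelian stage stays avoided. The same holds for an index of type (B) that is avoided at its last orbit.

First consider an abelian stage $(R,S)$. Suppose that the cosets $a_iL_i$ with $S_i=S$ cover $hU$. They are unions of left cosets of $R$, so they cover $hS$ by (3.2). Let $J$ index a minimal subfamily that covers $hS$. Since $L_j\cap S=R_j$ and $S/R$ is abelian, Theorem 1.1 gives
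$$\Big[S:\bigcap_{j\in J}R_j\Big]\le e^{|J|-1}.$$
For some $j\in J$, the group $S/R_j$ has order $v\le|J|$. The group $K/S$ acts faithfully on it, so
$$\log[K:S]\le\log_2v\cdot\log v\le2(v-1).$$
Thus $\log[K:\bigcap_{j\in J}R_j]\le3(|J|-1)$, contrary to (3.1). We can therefore choose $u\in U$ so that $hu$ avoids all these cosets.

Now consider the stage of an orbit $O$, and take $u$ uniformly at random in $U$. By (3.2), the inner automorphism of $N_O$ induced by $u$ is uniformly distributed. If $O$ is the last orbit of $L_i$, then $U\not\le R_i$, and so $UL_i=K$. Hence $hu\in a_iL_i$ with probability
$$\frac1{[K:L_i]}\le\frac{\delta_O}{\theta_O}.$$
There are fewer than $\theta_O$ such indices, so the probability that one of their cosets contains $hu$ is less than $\delta_O$. If the components in $O$ are not large, then $\delta_O=1$, and we choose $u$ to avoid these cosets.

Suppose that the components in $O$ are isomorphic to $A_m$ with $m\ge9$. Let $\mathcal T$ consist of the large components that lie in $O$, lie in an earlier orbit, or do not belong to $K$. The element $u$ fixes every $T\in\mathcal T$. It acts trivially on $\Omega_T$ for $T\in\mathcal T\setminus O$, and as independent uniform even permutations on the sets $\Omega_T$ with $T\in O$. In particular, $h$ and $hu$ have the same cycles contained in $\mathcal T$.

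At most $|O|$ of these cycles meet $O$. Select one $T\in O$ from each such cycle, and condition on the action of $u$ on the unselected components of $O$. The permutations $\rho_T(hu)$ for the selected $T$ are then independent, and each is uniform on a coset of $A_m$ in $S_m$.

More than a third of either coset consists of derangements. This is because the number of derangements is the integer nearest to $m!/e$, and the numbers of even and odd ones differ by $m-1$. So all the selected $\rho_T(hu)$ are derangements with probability at least $3^{-|O|}=\delta_O$. We may therefore choose $u$ so that this happens and $hu$ avoids the cosets whose last orbit is $O$.

After the last stage, (a) holds. To verify (b), take a cycle of the final $h$ through a large component belonging to $K$, and let $O$ be the last orbit that meets it. The cycle lies in the set $\mathcal T$ of that stage. All later multipliers act trivially on $\Omega_T$ for every $T\in\mathcal T$. So the cycle was already present at that stage, and its permutations $\rho_T$ were made derangements then and have not changed since. Thus (b) holds.

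This contradicts the assumption that the cosets cover $xK$, and (1.4) follows. ∎
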